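# On the volume and diameter of hyperbolic orbifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every hyperbolic $n$-orbifold has volume at least $n^{-cn}$ and diameter at least $n^{-c}$, where $c=20000$. Nothing is assumed about torsion, compactness or arithmeticity. The general bounds of Adeboye and Wei have the form $n^{-Cn^2}$ and $n^{-Cn}$. It follows that the quasiconformal homogeneity constant in dimension $n\ge 3$ is at least $1+n^{-c}$. This solves, with a polynomial bound, a problem of Bonfert-Taylor, Canary and Taylor.

## 1. Introduction

Let $\mathbf H^n\subset\mathbf R^{n+1}$ be the hyperboloid model of hyperbolic space, with standard basis $e_0,\dots,e_n$ and base point $e_0$, and let $G=\mathrm{SO}_0(n,1)$. A *hyperbolic $n$-orbifold* is a quotient $Q$ of $\mathbf H^n$ by a discrete group of isometries. We put
$$V_n=\inf_Q\operatorname{vol}(Q),\qquad \delta_n=\inf_Q\operatorname{diam}(Q).\tag{1.1}$$
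An orientable hyperbolic manifold $N$ is *$K$-quasiconformally homogeneous* if any point can be carried to any other by a $K$-quasiconformal homeomorphism of $N$. Here $K$ bounds the maximal dilatation. We write $K_n$ for the infimum of the $K$ for which some such $n$-manifold other than $\mathbf H^n$ exists.

Kazhdan and Margulis [KM] proved that $V_n>0$. For general $n$, the best published estimates we know are that of Adeboye and Wei [AW] and its refinement in [AWW]. In rounded form, the first reads as follows.

**Theorem 1.2.** *For $n\ge2$ we have $V_n\ge n^{-3n^2}$.*

Both estimates come from a ball embedded in a quotient of $G$, and both have exponent of order $n^2\log n$. Bounds of the form $n^{-Cn}$ are classical for manifolds of even dimension, by the Gauss–Bonnet formula, and for cusped manifolds [Ke]. For arithmetic orbifolds, Belolipetsky [B1] and Belolipetsky and Emery [BE] showed that the least volume grows super-exponentially. We need only a weak consequence of their formulas.

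**Theorem 1.3.** *If $n\ge1000$ and $\Gamma$ is an arithmetic lattice in $G$, then $\operatorname{vol}(\Gamma\backslash\mathbf H^n)\ge1$.*

Belolipetsky [B2, §5] suggests that the Margulis constant of $\mathbf H^n$ decays only polynomially. By an inequality of Gelander recalled there, this would give $V_n\ge n^{-Cn}$. Our main result proves that bound unconditionally.

**Theorem 1.4.** *Let $c=20000$. For every $n\ge2$,*
$$V_n\ge n^{-cn},\qquad \delta_n\ge n^{-c}.\tag{1.5}$$

In particular, a hyperbolic $n$-manifold $N$ of finite volume has at most $n^{cn}\operatorname{vol}(N)$ isometries. We have not tried to make $c$ small. We do not estimate the Margulis constant itself, nor do we prove the conjecture that $V_n$ grows with $n$.

Bonfert-Taylor, Canary, Martin and Taylor [BCMT] proved that $K_n>1$ for $n\ge3$. Problem 4 of [BCT] asks for an explicit bound in every dimension. The approach proposed there uses [AW] and leads to a bound of the form $1+n^{-Cn}$. Theorem 1.4 gives a polynomial one.

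**Corollary 1.6.** *For every $n\ge3$ we have $K_n\ge1+n^{-c}$.*

The proof works with frames of four vectors, which depend on fewer than $5n$ parameters. Give the Lie algebra $\mathfrak g$ the norm $|X|^2=\frac12\operatorname{tr}(XX^T)$ and give $G$ the corresponding left invariant metric. Let $\ell(h)$ be the distance from $1$ to $h$, and let $B(r)=\{h:\ell(h)\le r\}$. Let $M=\mathrm{SO}(n-4)$ be the subgroup fixing $e_0,\dots,e_4$. For a lattice $\Gamma\subset G$ put
$$D=\operatorname{diam}(\Gamma\backslash G/M)\in(0,\infty].\tag{1.7}$$
Theorem 1.4 rests on the next two statements.

**Theorem 1.8.** *If $n\ge1000$ and $D\le n^{-14}$, then $\Gamma$ is arithmetic.*

**Theorem 1.9.** *If $n\ge1000$ and $D>n^{-14}$, then there is $g\in G$ such that*
$$g^{-1}\Gamma g\cap B(n^{-3400})M=\{1\}.$$

Section 2 contains four lemmas. Theorem 1.8 is proved in §3 by the harmonic map approach to arithmeticity of Corlette [C2] and Gromov and Schoen [GS], with a dimension count in place of their vanishing theorems. Theorem 1.9 is proved in §4. It is a quantitative form of the Mautner phenomenon, and it uses the expansion of small elements by a random conjugation, as in [KM] and [GLM]. Theorem 1.4 and Corollary 1.6 are deduced in §5.

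## 2. Preliminary results

In §§2–4 we assume $n\ge1000$. We write $p=\dim G=n(n+1)/2$ and $\mathcal F=\Gamma\backslash G$. Integrals with no domain indicated are taken against the invariant probability measure on $\mathcal F$, and a bar denotes the mean. For $X\in\mathfrak g$ we put $Xf(g)=\frac{d}{ds}f(g\exp sX)|_{s=0}$. The operator norm is $\|\cdot\|$.

The metric on $G$ is also right invariant under $\mathrm{SO}(n)$. Since $|[X,Y]|\le3|X||Y|$, we have
$$\|\operatorname{Ad}h\|\le e^{3\ell(h)},\qquad \ell(hzh^{-1})\le\|\operatorname{Ad}h\|\,\ell(z).\tag{2.1}$$
Koszul's formula gives $|\nabla_XY|\le\frac92|X||Y|$, so all sectional curvatures of $G$ are at least $-64$. The Bishop–Gromov inequality then gives
$$\operatorname{vol}B(r)\le1.1\,(r/s)^p\operatorname{vol}B(s)\qquad(0<s\le r\le n^{-2}).\tag{2.2}$$

The first two lemmas are used in §3. We regard a $\Gamma$-invariant tensor field $T$ on $\mathbf H^n$ as a function on $\mathcal F$ by taking its components in the frame $ge_1,\dots,ge_n$. Its mean $\overline T$ is an $\mathrm{SO}(n)$-invariant tensor.

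**Lemma 2.3.** *Suppose $D\le n^{-4}$. If $T$ is a $\Gamma$-invariant tensor field of class $W^{1,1}_{\rm loc}$ with at most four indices, then*
$$\int|T-\overline T|\le n^7D\int\bigl(|T|+|\nabla T|\bigr).$$

**Proof.** Let $r=n^2D$, and let $Pf(g)$ be the mean of $f$ over $gB(r)$. The operator $P$ is symmetric and preserves right $M$-invariance.

Given $g,g'\in G$, there is $z\in B(D)$ with $g'\in\Gamma gzM$. The balls $gB(r)$ and $gzB(r)$ both contain $gB(r-D)$, which has at least half their volume by (2.2). Hence $P$ reduces the oscillation of a bounded $M$-invariant function by a factor of at least $2$. If $f$ is $M$-invariant with mean zero, then
$$\int|Pf|=\int f\cdot P(\operatorname{sgn}Pf)\le\tfrac12\int|f|.$$
Right invariance of the measure gives $\int|f-Pf|\le r\int|\nabla f|$. Therefore $\int|f|\le2r\int|\nabla f|$.

Each component of $T$ becomes $M$-invariant after right translation by an element of $\mathrm{SO}(n)$. Its gradient on $\mathcal F$ has length at most $|\nabla T|+4|T|$. Summing over at most $n^4$ components proves the lemma. $\square$

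In the next lemma and in §3, skew matrices carry the inner product $\operatorname{tr}(AA'^T)$.

**Lemma 2.4.** *Let $A_1,\dots,A_n$ be real skew matrices of size $n+1$. Put $T_{ij}=\langle A_i,A_j\rangle$ and $e=\operatorname{tr}T$. Then*
$$\sum_{i,j}|[A_i,A_j]|^2\ge\frac{2e^2}{n+1}-|T|^2.$$

**Proof.** The left side equals
$$2\operatorname{tr}\Bigl(\bigl(\textstyle\sum_iA_i^2\bigr)^2\Bigr)-2\sum_{i,j}\operatorname{tr}(A_iA_jA_iA_j).$$
The first term is at least $2e^2/(n+1)$. For the second, let $R_{abcd}=\sum_i(A_i)_{ab}(A_i)_{cd}$. Then $|R|=|T|$, and
$$0\le\sum_{a,b,c,d}(R_{abcd}+R_{acdb}+R_{adbc})^2=3|T|^2-6\sum_{i,j}\operatorname{tr}(A_iA_jA_iA_j).\qquad\square$$

The remaining two lemmas are used in §4. In terms of matrix units, an orthonormal basis of $\mathfrak g$ is
$$Z_{0j}=E_{0j}+E_{j0}\quad(j\ge1),\qquad Z_{ij}=E_{ij}-E_{ji}\quad(1\le i<j).$$
Put $N_i=(Z_{0i}+Z_{1i})/\sqrt2$ for $2\le i\le n$, and identify the span of these vectors with $\mathbf R^{n-1}$. Let $X^+$ be the orthogonal projection of $X\in\mathfrak g$ to this span. Let $X^\perp$ be its projection to the span of $N_5,\dots,N_n$. The group $M$ fixes $N_2,N_3,N_4$ and acts on the other $N_i$ by its standard representation.

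For $t>1$ and $0<\beta<1$ put
$$a=\exp(-(\log t)Z_{01}),\qquad k_\theta=\exp(\theta Z_{12}),\qquad \Omega=\{k_\theta ak_{\theta'}:0\le\theta,\theta'\le\beta\}.$$
The set $\Omega$ lies in $H=\mathrm{SO}_0(2,1)$, which commutes with $M$. The map $\operatorname{Ad}a^{-1}$ is symmetric with eigenvalues $t,1,t^{-1}$, and the $N_i$ span its $t$-eigenspace. Also $\|\operatorname{Ad}k_\theta-1\|\le|\theta|$. Thus, for $h\in\Omega$,
$$\|\operatorname{Ad}h^{-1}\|=t,\qquad|\operatorname{Ad}(h^{-1})X-tX^+|\le(2\beta t+1)|X|.\tag{2.5}$$
Let $\mathcal Af(g)$ be the mean of $f(gk_\theta ak_{\theta'})$ over $0\le\theta,\theta'\le\beta$. The following estimate requires no spectral gap for $\Gamma$.

**Lemma 2.6.** *Suppose $t\ge10^9$. If $f\in L^2(\mathcal F)$ and $\int_Mf(gm)\,dm=0$ for almost every $g$, then*
$$\|\mathcal Af\|_2\le40\,\beta^{-2}t^{-1/3}\|f\|_2.$$

**Proof.** For a unitary representation $\pi$ of $G$, let $\pi'$ be the representation of $H$ on the orthogonal complement of the $M$-fixed vectors. We claim that $\pi'$ is weakly contained in the regular representation of $H$.

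By direct integral decomposition, we may take $\pi$ irreducible and nontrivial. By [CHH, Theorem 1], it suffices to find a dense set of vectors whose matrix coefficients lie in $L^2(H)$. The $\mathrm{SO}(n)$-finite vectors of $\pi'$ are dense, and Haar measure on $H$ has radial density $\sinh s$. It is therefore enough to show that their coefficients at $\exp(sZ_{01})$ are $O(e^{-3|s|/4})$. The implied constants are irrelevant.

Let $\rho=(n-1)/2$. By Hirai's classification ([H]; see also [MO, §3]), either $\pi$ is tempered, or it is a Langlands quotient with parameters $(\tau,\nu)$, where $\tau$ is an irreducible representation of $\mathrm{SO}(n-1)$ and
$$0<\nu\le\rho-1\ \text{ if }\tau\ne1,\qquad 0<\nu<\rho\ \text{ if }\tau=1.$$
The coefficients of $\mathrm{SO}(n)$-finite vectors are $O(e^{(\nu-\rho+\epsilon)|s|})$ for every $\epsilon>0$, with $\nu=0$ in the tempered case [Kn, Ch. VIII]. This gives the required decay except for the spherical complementary series.

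In that case put $\lambda=\rho-\nu$. The $\mathrm{SO}(n)$-finite vectors are the polynomials on $S^{n-1}$. A coefficient of the vector $f_1$ has the form
$$\int_{S^{n-1}}|g'|^\lambda\,(f_1\circ g)\,f_2,$$
where $f_2$ is a polynomial and $|g'|$ is the conformal factor. Since $f_1$ has zero $M$-average, it vanishes at $\pm e_1$. Write the first coordinate on the sphere as $\tanh x$. Then $f_1=O(\operatorname{sech}x)$, and $\exp(sZ_{01})$ acts by $x\mapsto x+s$. The coefficient is bounded by a constant times
$$\int_{\mathbf R}\frac{(\cosh x)^{\lambda+1-n}}{\cosh^{\lambda+1}(x+s)}\,dx\le4e^{-|s|}\int_{\mathbf R}(\cosh x)^{\lambda+2-n}\,dx.$$
The last integral is finite, and the claim follows.

It remains to bound $\mathcal A$ on $L^2(H)$. The positive measure defining $\mathcal A$ is at most $(2\pi/\beta)^2$ times the probability measure obtained by letting $\theta$ and $\theta'$ run over the whole circle. Convolution with the latter has norm equal to the Harish-Chandra function
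$$P_{-1/2}(\cosh\log t)\le(1+\log t)\,t^{-1/2}\le t^{-1/3}.\qquad\square$$

**Lemma 2.7.** *Let $|X|=1$ and $0<\alpha\le\frac12$. For $k$ uniformly distributed in $\mathrm{SO}(n)$, the probability that $|(\operatorname{Ad}(k^{-1})X)^\perp|<\alpha$ is at most $5n\sqrt\alpha$.*

**Proof.** Write $X=\sum b_jZ_{0j}+A$ with $A\in\mathfrak{so}(n)$, and put $x=ke_1$, $y=ke_5$. The event in question bounds the $N_5$-coordinate, so it implies
$$|\langle b,y\rangle+\langle x,Ay\rangle|<\sqrt2\,\alpha.$$
A coordinate of a random unit vector in $\mathbf R^n$ or $\mathbf R^{n-1}$ has density at most $\sqrt n$. Given $y$, the vector $x$ is uniform on the unit sphere of the hyperplane orthogonal to $y$, and this hyperplane contains $Ay$. Hence the part of the event where $|Ay|\ge\sqrt\alpha$ has probability at most $3\sqrt{n\alpha}$.

On the remaining part, both $|Ay|$ and $|\langle b,y\rangle|$ are less than $2\sqrt\alpha$. Either $b$ or some row of $A$ has length at least $n^{-1/2}$. So this part has probability at most $4n\sqrt\alpha$. $\square$

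## 3. Case where $D\le n^{-14}$

In this section we prove Theorem 1.8. The hypothesis makes $\Gamma$ cocompact.

We use the standard criterion for arithmeticity; see [BFMS, §§2, 3.2]. The numbers $\operatorname{tr}\operatorname{Ad}\gamma$, $\gamma\in\Gamma$, generate a number field $F\subset\mathbf R$. The group $\operatorname{Ad}\Gamma$ is a Zariski dense subgroup of $\mathbf G(F)$, where $\mathbf G$ is an adjoint $F$-form of $\mathrm{SO}(n+1)$. The lattice $\Gamma$ is arithmetic if its image in $\mathbf G(F_\sigma)$ is bounded at every place $\sigma$ other than the inclusion $F\subset\mathbf R$.

Fix such a place. If $\sigma$ is finite, let $\mathcal Y$ be the Euclidean building of $\mathbf G(F_\sigma)$. If $\sigma$ is infinite, embed $F_\sigma$ in $\mathbf C$ and let $\mathcal Y=\mathrm{SO}(n+1,\mathbf C)/\mathrm{SO}(n+1)$.

By Zariski density there is an equivariant energy minimizing map $u:\mathbf H^n\to\mathcal Y$; see [GS, Theorem 7.1] and [C1]. These theorems apply directly to a torsion free normal subgroup of finite index. The barycenter of the finitely many $\Gamma$-translates of the resulting map is $\Gamma$-equivariant, and it still minimizes energy by convexity.

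It suffices to show that $u$ is constant. Put
$$T_{ij}=\langle u_i,u_j\rangle,\qquad e=\operatorname{tr}T,\qquad S=\nabla du,$$
where $u_i$ denotes the derivative of $u$ along the $i$th frame vector. Wherever $u$ is smooth, the Bochner formula of Eells and Sampson reads
$$\tfrac12\Delta e=|S|^2+q-(n-1)e.\tag{3.1}$$
Here $q\ge0$ is the term contributed by the curvature of $\mathcal Y$.

For infinite $\sigma$ the map $u$ is smooth. For finite $\sigma$ we use [GS, Theorem 6.4 and §7]. The map is Lipschitz, and off a closed set of Hausdorff codimension at least two it is locally a harmonic map into a Euclidean apartment. Moreover, there are cutoff functions $\chi_j\to1$ vanishing near the singular set with $\int|S||\nabla\chi_j|\to0$. Thus (3.1) may be integrated in both cases, and
$$\int|S|^2+\int q=(n-1)\bar e.\tag{3.2}$$

We have $|T|\le e$ and $|\nabla T|\le2\sqrt e\,|S|$. The singular set has zero $(n-1)$-dimensional measure, so $T$ is of class $W^{1,1}_{\rm loc}$. By (3.2), $\int|\nabla T|\le2\sqrt n\,\bar e$. Since $\overline T=(\bar e/n)I$, Lemma 2.3 gives
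$$\int\Bigl|T-\frac{\bar e}{n}I\Bigr|\le n^8D\,\bar e\le n^{-6}\bar e.\tag{3.3}$$
We now suppose that $\bar e>0$ and derive a contradiction.

### Case where $\sigma$ is finite

The building has dimension at most $(n+1)/2<n$. Hence $T$ is singular almost everywhere, and the integrand in (3.3) is at least $\bar e/n$. This is impossible.

### Case where $\sigma$ is infinite

The tangent spaces of $\mathcal Y$ are copies of $\sqrt{-1}\,\mathfrak{so}(n+1)$ and have dimension $p$. The curvature tensor is $R^{\mathcal Y}(P_1,P_2)P_3=-[[P_1,P_2],P_3]$. Writing $u_j=\sqrt{-1}A_j$, we have $q=\sum_{i,j}|[A_i,A_j]|^2$.

We first bound $e$. By (3.2), (3.3) and Markov's inequality, there is a point at which
$$q\le3n\bar e,\qquad|T-(\bar e/n)I|\le n^{-2}\bar e.$$
At that point Lemma 2.4 gives
$$q\ge\Bigl(\frac{2(1-n^{-3/2})^2}{n+1}-\frac{(1+n^{-3/2})^2}{n}\Bigr)\bar e^{\,2}\ge\frac{\bar e^{\,2}}{2n}.$$
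Hence $\bar e\le6n^2$.

Let $e$ attain its maximum at $x$. By (3.1), $\Delta e\ge-2n\,e(x)$ everywhere. The ratio of volume to boundary area for a hyperbolic ball of radius $s$ is at most $s/n$. So the mean of $e$ over the sphere of radius $s$ about $x$ is at least $(1-s^2)e(x)$. Its mean over the ball of radius $\frac12$ about $x$ is therefore at least $\frac34e(x)$.

Every ball of radius $\frac12+D$ contains a $\Gamma$-translate of this ball and has at most twice its volume. Averaging over the center gives $\bar e\ge\frac38e(x)$. Thus
$$e\le18n^2\quad\text{everywhere}.\tag{3.4}$$

Next we bound $\nabla S$ in terms of $S$. The tensor $S$ is symmetric and trace free. With $R$ the curvature tensor of $\mathbf H^n$, the Ricci identity gives
$$\nabla_iS_{jk}-\nabla_jS_{ik}=C_{ijk},\qquad C_{ijk}=R^{\mathcal Y}(u_i,u_j)u_k-du(R(e_i,e_j)e_k).$$
Differentiating and using $\sum_i\nabla_iS_{ik}=\sum_iC_{iki}$, we find
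$$\Delta S_{jk}=\sum_i\Bigl(([\nabla_i,\nabla_j]S)_{ik}+\nabla_iC_{ijk}+\nabla_jC_{iki}\Bigr).$$
Both curvature tensors are parallel, and $|R^{\mathcal Y}(P_1,P_2)P_3|\le4|P_1||P_2||P_3|$. So the first term in the sum has length at most $(4e+2)|S|$, and each of the other two has length at most $(12e+1)|S|$. By (3.4),
$$|\Delta S|\le n^2(28e+4)|S|\le n^5|S|.$$
Integration by parts yields
$$\int|\nabla S|^2\le n^5\int|S|^2.\tag{3.5}$$

We claim that $S=0$. Otherwise put $b=(\int|S|^2)^{1/2}>0$ and consider the linear maps
$$\Phi=\bar e^{\,-1/2}du\oplus b^{-1}S:\ \mathbf R^n\oplus\operatorname{Sym}^2_0\mathbf R^n\longrightarrow T\mathcal Y,$$
where the subscript $0$ means trace free. The domain has dimension $n+p-1>p$. Hence the form $\Sigma=\Phi^*\Phi$ is singular at every point.

The two summands of the domain are inequivalent irreducible representations of $\mathrm{SO}(n)$. By Schur's lemma, $\overline\Sigma$ is block diagonal, equal to $1/n$ on the first summand and $1/(p-1)$ on the second. It follows that $|\Sigma-\overline\Sigma|\ge n^{-2}$ everywhere.

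On the other hand, $\int|\Phi|^2=2$, and $\int|\nabla\Phi|^2\le n+n^5$ by (3.2) and (3.5). So $\int|\Sigma|\le2$ and $\int|\nabla\Sigma|\le4n^3$. Each of the four blocks of $\Sigma$ has at most four indices, and Lemma 2.3 gives
$$\int|\Sigma-\overline\Sigma|\le4n^7D(2+4n^3)\le n^{-3}.$$
This contradiction proves the claim.

Thus $du$ is parallel and nonzero, and $u$ is a homothety onto a totally geodesic subspace of $\mathcal Y$. The infinitesimal transvections along this subspace generate a real subalgebra $\mathfrak g'\subset\mathfrak{so}(n+1,\mathbf C)$. The map $u$ identifies $\mathfrak g'$ with $\mathfrak g$, equivariantly for $\Gamma$.

The natural map $\mathfrak g'\otimes\mathbf C\to\mathfrak{so}(n+1,\mathbf C)$ is an isomorphism, since both algebras are simple and have the same dimension. Therefore $\sigma(\operatorname{tr}\operatorname{Ad}\gamma)=\operatorname{tr}\operatorname{Ad}\gamma$ for all $\gamma\in\Gamma$. This says that $\sigma$ is the excluded place, and Theorem 1.8 is proved. $\square$

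## 4. Case where $D>n^{-14}$

In this section we prove Theorem 1.9. The lattice need not be cocompact. We begin by constructing a function whose derivatives are controlled from above and, on average, from below.

**Lemma 4.1.** *There is a right $M$-invariant $C^2$ function $\phi$ on $\mathcal F$ such that*
$$|X\phi|\le2|X|,\qquad|YX\phi|\le n^{20}|X||Y|\qquad(X,Y\in\mathfrak g)\tag{4.2}$$
*and*
$$\sum_{i\ge5}\int(N_i\phi)^2\ge n^{-43}.\tag{4.3}$$

**Proof.** Put $R=n^{-14}/4$. Two $M$-orbits in $\mathcal F$ are more than $4R$ apart, so one of them has a $2R$-neighborhood of measure at most $\frac12$. Let $\psi$ be the distance to this orbit.

Choose a smooth function $\chi$ with $\chi=0$ on $[0,R]$, $\chi'=1$ on $[2R,\infty)$ and $0\le\chi''\le2/R$. Then $f=\chi\circ\psi$ is $M$-invariant and $1$-Lipschitz, and $\int|\nabla f|^2\ge\frac12$. The Laplacian comparison theorem gives, in the sense of distributions,
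$$\Delta f\le2/R+8(p-1)\coth8R\le4n^{16}.\tag{4.4}$$

Let $r=n^{-17}$, and let $\kappa$ be the multiple of $\max(r-\ell,0)$ with integral $1$ on $G$. Define
$$\phi(g)=\int_Gf(gh)\kappa(h)\,dh.$$
Since $\kappa$ is invariant under conjugation by $M$, the function $\phi$ is $M$-invariant. Also $|\phi-f|\le r$. Regarding $\nabla f$ as a $\mathfrak g$-valued function, we have
$$X\phi(g)=\int_G\bigl\langle\nabla f(gh),\,\kappa(h)\operatorname{Ad}(h^{-1})X\bigr\rangle\,dh.$$
With (2.1), this gives the first bound in (4.2). To differentiate again, replace $g$ by $g\exp sY$ and change variables so that the derivative falls on the second factor. This shows that $\phi$ is $C^2$ and that
$$|YX\phi|\le\Bigl(4\int_G|\nabla\kappa|+12\Bigr)|X||Y|.$$
By (2.2),
$$\int_G|\nabla\kappa|=\frac{\operatorname{vol}B(r)}{\int_0^r\operatorname{vol}B(s)\,ds}\le\frac{1.1(p+1)}{r}.$$
The second bound in (4.2) follows.

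Test (4.4) against the Lipschitz function $r+\phi-f$, which takes values in $[0,2r]$. This is legitimate because $\mathcal F$ is complete and has finite volume. We obtain
$$\int\langle\nabla f,\nabla\phi\rangle\ge\int|\nabla f|^2-8n^{16}r\ge\tfrac14.$$
Hence $\int|\nabla\phi|^2\ge\frac1{16}$.

Let $\epsilon$ be the largest of the numbers $\int|Z_{ji}\phi|$ with $j\le4<i$. For these indices, $\int(Z_{ji}\phi)^2\le2\epsilon$. For $j<k\le4$ we have $Z_{jk}=\pm[Z_{j5},Z_{k5}]$, so integration by parts and (4.2) give $\int(Z_{jk}\phi)^2\le2n^{20}\epsilon$. The remaining basis vectors are tangent to $M$ and annihilate $\phi$. Therefore
$$\tfrac1{16}\le(10n+20n^{20})\epsilon,$$
and $\epsilon\ge n^{-21}$.

It follows that $\int|(Z_{0i}\pm Z_{ji})\phi|\ge n^{-21}$ for some sign and some $1\le j\le4<i$. We may translate $\phi$ on the right by a rotation of $e_1,\dots,e_4$, since this preserves $M$-invariance and (4.2). In this way we arrange that $j=1$ and that the sign is $+$. Then (4.3) holds. $\square$

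**Proof of Theorem 1.9.** Define $v=(N_2\phi,\dots,N_n\phi):\mathcal F\to\mathbf R^{n-1}$. By Lemma 4.1, $v$ is $n^{20}$-Lipschitz and
$$|v|\le2,\qquad\int|v^\perp|^2\ge n^{-43},\qquad v(gm)=m^{-1}v(g)\quad(m\in M).\tag{4.5}$$
Fix the parameters
$$\alpha=n^{-92},\quad\beta=n^{-116},\quad t=n^{1530},\quad\epsilon=n^{-1700},\quad\eta=n^{-3400}.$$
Write $\Gamma_g=g^{-1}\Gamma g$. Call $X\in\mathfrak g$ *short at $g$* if $0<|X|\le\epsilon$ and $\exp X\in\Gamma_g$.

Decompose the matrix valued function $vv^T$ as $W_0+W_1$, where $W_0$ is its $M$-average. By (4.5), $W_0$ is block diagonal and positive semidefinite, and its block on the last $n-4$ coordinates is $|v^\perp|^2I/(n-4)$. The function $W_1$ has zero $M$-average and Euclidean norm at most $4$.

We choose $g$ with the following three properties.

1. $\mathcal A(|v^\perp|^2)(g)\ge n^{-44}$.
2. $|\mathcal AW_1(g)|\le n^{-230}$.
3. If some vector is short at $g$, then some vector $X$ short at $g$ satisfies $|X^\perp|\ge\alpha|X|$.

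By (4.5), the first property holds on a set of measure at least $(n^{-43}-n^{-44})/4>n^{-44}$. Lemma 2.6, applied to each entry, gives
$$\int|\mathcal AW_1|\le160\,\beta^{-2}t^{-1/3}\le n^{-277},$$
so the second property fails on a set of measure at most $n^{-47}$. If $X$ is short at $g$ and $k\in\mathrm{SO}(n)$, then $\operatorname{Ad}(k^{-1})X$ is short at $gk$. By Lemma 2.7 and Fubini's theorem, the third property fails on a set of measure at most $5n^{-45}$. Hence such a $g$ exists.

Let $w\in\mathbf R^{n-1}$ satisfy $|w|\le1$ and $|w^\perp|\ge\alpha$. The first two properties give
$$\mathcal A\bigl(\langle v,w\rangle^2\bigr)(g)\ge\alpha^2n^{-45}-n^{-230}\ge n^{-230}.$$
Consequently, for every such $w$,
$$\max_{h\in\Omega}|\langle v(gh),w\rangle|\ge n^{-115}.\tag{4.6}$$

We show first that no vector is short at $g$. Otherwise take $X$ as in the third property. For $h\in\Omega$ put $Y=\operatorname{Ad}(h^{-1})X$. Then $gh\exp Y$ and $gh$ define the same point of $\mathcal F$. Taylor's formula and (4.2) give
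$$|Y\phi(gh)|\le n^{20}|Y|^2\le n^{20}t^2|X|^2.$$
Put $w=X^+/|X|$. By (2.5) and (4.2),
$$|\langle v(gh),w\rangle|\le n^{20}t\epsilon+4\beta+2/t<n^{-115}$$
for all $h\in\Omega$. This contradicts (4.6).

Now let $\gamma=zm\in\Gamma_g$, with $z\in B(\eta)$ and $m\in M$. Each $h\in\Omega$ commutes with $m$, so
$$v(gh)=v(gzmh)=m^{-1}v\bigl(gh\cdot h^{-1}zh\bigr).$$
By (2.1) and (2.5) we have $\ell(h^{-1}zh)\le t\eta$. Hence
$$|(m-1)v(gh)|\le n^{20}t\eta\qquad(h\in\Omega).$$
If $m\ne1$, let $w$ be a unit eigenvector for the largest eigenvalue of $(m-1)^T(m-1)$. Then $w=w^\perp$, and $|(m-1)v|\ge\|m-1\|\,|\langle v,w\rangle|$. By (4.6),
$$\|m-1\|\le n^{135}t\eta=n^{-1735}.$$
This bound is trivially true when $m=1$.

It follows that $\|\gamma-1\|\le n^{-1734}$, so $\gamma=\exp X$ with $|X|\le\epsilon$. Since no vector is short at $g$, we conclude that $\gamma=1$. $\square$

## 5. Volume, diameter and homogeneity

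**Proof of Theorem 1.4.** We show that every hyperbolic $n$-orbifold $Q$ satisfies
$$\operatorname{vol}(Q)\ge n^{-18000n}.\tag{5.1}$$
For $n<1000$ this follows from Theorem 1.2. So let $n\ge1000$, and assume that $Q$ has finite volume. At the cost of a factor $2$ we may take $Q=\Gamma\backslash\mathbf H^n$ with $\Gamma\subset G$.

If $D\le n^{-14}$, then Theorems 1.8 and 1.3 apply. Otherwise Theorem 1.9 lets us conjugate $\Gamma$ so that
$$\Gamma\cap B(\eta)M=\{1\},\qquad\eta=n^{-3400}.\tag{5.2}$$

Suppose that $\gamma\in G$ satisfies $|\gamma e_j-e_j|\le8\eta/n^2$ for $0\le j\le4$. We can return $\gamma e_0$ to $e_0$ by a translation, and then return the other four vectors in turn by plane rotations, each fixing the vectors already in place. Each motion has length at most twice the current error and multiplies the error by at most $4$. The total length is at most $682\cdot8\eta/n^2<\eta$. Thus $\gamma\in B(\eta)M$.

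Let $\Lambda$ be the set of elements of $\Gamma$ that move $e_0$ a hyperbolic distance at most $2$. These satisfy $\|\gamma^{\pm1}\|<8$. Divide $[-8,8]^{n+1}$ into at most $(n^3/\eta)^{n+1}$ cubes of diameter at most $\eta/n^2$.

Suppose that $\gamma_1,\gamma_2\in\Lambda$ and that $\gamma_1e_j$ and $\gamma_2e_j$ lie in a common cube for each $j\le4$. Then $\gamma_1^{-1}\gamma_2\in B(\eta)M$, and $\gamma_1=\gamma_2$ by (5.2). Hence
$$\#\Lambda\le n^{17015(n+1)}.$$
The unit ball about $e_0$ has volume at least $n^{-n}$, and it maps to $Q$ with multiplicity at most $\#\Lambda$. Therefore
$$\operatorname{vol}(Q)\ge n^{-n-17015(n+1)}\ge2n^{-18000n}.$$
This proves (5.1).

A hyperbolic ball of radius $r\le1$ has volume at most $(3r)^n$. So (5.1) gives
$$\operatorname{diam}(Q)\ge\tfrac13n^{-18000},\tag{5.3}$$
and both inequalities in (1.5) follow. $\square$

**Proof of Corollary 1.6.** Let $\psi_n(K)$ be the supremum of the distances by which points of $\mathbf H^n$ are moved by $K$-quasiconformal homeomorphisms with identity boundary values. Suppose that $N\ne\mathbf H^n$ is $K$-quasiconformally homogeneous and $n\ge3$. By [BCMT] (see also [BCT, §3]), $N$ is a regular cover of a closed hyperbolic orbifold of diameter at most $\psi_n(K)$.

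Manojlović and Vuorinen [MV] proved that $\psi_n(K)\le9(K-1)$ for all $n$ and $1\le K\le17$. By (5.3), either $K>17$ or
$$K-1\ge\tfrac1{27}n^{-18000}\ge n^{-c}.\qquad\square$$
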